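\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Sing}{\mathrm{Sing}\,}
\newcommand{\Mod}{\mathrm{Mod}}

\title{Connected components of the family of smooth space curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $H(d,g)$ be the open subscheme of the Hilbert scheme of complex projective
three-space that parametrizes smooth connected curves of degree $d$ and genus
$g$. Its connected components are the deformation classes of smooth space
curves. Ellia, Hirschowitz and Mezzetti proved that no polynomial in $d$ bounds
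the number of \emph{irreducible} components of $H(d,g)$.

We prove that the same is true of the \emph{connected} components. For each $N$
and every sufficiently large $d$, there is a genus $g$ for which $H(d,g)$ has
more than $d^N$ connected components (Theorem \ref{main}). The components that
we construct consist of curves on normal surfaces containing several skew lines.

The main step concerns specialization. Consider smooth curves of large degree
on smooth surfaces of degree $s$, with genus close to Halphen's bound, whose
class is a multiple of the plane class modulo two. We show that every smooth
limit of such curves lies on a normal surface of degree $s$
(Theorem \ref{normal}). The proof uses quasimorphisms on mapping class groups.
\end{abstract}

\section{Introduction}
Section \ref{context} recalls earlier work on families of smooth space curves.
Sections \ref{mcg} and \ref{covers} prepare two tools, one about products of
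Dehn twists and one about covers of the plane. Section \ref{results} states the
questions and outlines our answers, which are proved in Section \ref{proofs}.

We work over $\mathbb C$. The scheme $H(d,g)$ parametrizes the smooth connected
curves of degree $d$ and genus $g$ in $\PP^3$. The letter $H$ alone denotes a
hyperplane class or its pullback, and $\sim$ denotes linear equivalence. On a
normal surface we use Mumford's rational intersection numbers \cite{Mu1}.

\subsection{Irreducible and connected components.}\label{context}
The full Hilbert scheme is connected, by a theorem of R.~Hartshorne \cite{H1}.
Hartshorne, P.~Lella and E.~Schlesinger showed that the smooth curves of given
degree and genus can even be joined through locally Cohen--Macaulay curves
\cite{HLS}. They cannot always be joined through smooth curves. The classical
example is $H(9,10)$, which has two connected components; see \cite{H2} for a
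survey of such questions.

L.~Ein proved that $H(d,g)$ is irreducible for $d\ge g+3$ \cite{Ein}. In the
other direction, Ph.~Ellia, A.~Hirschowitz and E.~Mezzetti proved that the
number of irreducible components admits no polynomial bound \cite{EHM}. Many
irreducible components come from divisor classes on surfaces. For instance,
J.~O.~Kleppe and J.~C.~Ottem construct components from smooth surfaces that
contain a line \cite{KO}, and our families are of a similar kind.

Such constructions do not tell whether the components meet. An irreducible
component can be detected at its general point, whereas for a connected
component one must know all the smooth curves in the closure. Smooth
specializations are hard to control. They were studied by Ellia and Hartshorne
\cite{EH}, in connection with the question of Peskine and Koll\'ar whether a
smooth limit of complete intersections is a complete intersection (see
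\cite{Ku}, and \cite{MK} for counterexamples in positive characteristic). The
difficulty is that the surface containing the curve may break up in the limit,
while the curve stays smooth on one of the pieces.

\subsection{Products of Dehn twists.}\label{mcg}
A \emph{homogeneous quasimorphism} on a group $G$ is a function
$\varphi:G\to\mathbb R$ such that $\varphi(ab)-\varphi(a)-\varphi(b)$ is bounded
and $\varphi(a^k)=k\varphi(a)$ for $k\in\ZZ$. It is constant on conjugacy
classes and additive on commuting elements.

H.~Endo and D.~Kotschick used Lefschetz fibrations to show that separating Dehn
twists are detected by such functions \cite{EK}. We need the following more
precise result of M.~Bestvina, K.~Bromberg and K.~Fujiwara. It is the case of
multitwists in their criterion for positive stable commutator length
\cite{BBF}, combined with Bavard duality \cite{Ba}.

\begin{lemma}\label{bbf}
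Let $G$ have finite index in the mapping class group of an oriented surface of
finite type and negative Euler characteristic. Let
$a=\prod T_{\gamma_i}^{n_i}\in G$, where the $\gamma_i$ are disjoint,
essential, pairwise non-isotopic simple closed curves. Suppose that for some
$G$-orbit of curves the sum of the $n_i$ with $\gamma_i$ in that orbit is not
zero. Then $\varphi(a)\ne0$ for some homogeneous quasimorphism $\varphi$ on $G$.
\end{lemma}

Let $\Sigma$ be a punctured oriented surface of negative Euler characteristic,
let $y\in\Sigma$, and let $\Mod(\Sigma,y)$ be the mapping class group with $y$
marked. Let $\gamma$ be an oriented simple closed curve through $y$ that is not
null-homotopic in $\Sigma$. Pushing $y$ once around $\gamma$ gives the class
\[
P_\gamma=T_{\gamma'}T_{\gamma''}^{-1}\in\Mod(\Sigma,y),
\]
where $\gamma',\gamma''$ bound an annular neighborhood of $\gamma$. By the
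Birman exact sequence, $P_\gamma$ has infinite order \cite[\S4.2]{FM}. We call
a class $\varepsilon\in H^1(\Sigma\setminus y,\ZZ/2)$ \emph{odd} if it is
nonzero on a small loop around $y$.

\begin{lemma}\label{twists}
Fix $\gamma$ as above, an element $h\in\Mod(\Sigma,y)$ commuting with
$P_\gamma$, and positive integers $n,e$. There are only finitely many even
integers $k$ for which $P_\gamma^kh=\alpha^e$, with $\alpha$ a product of at
most $n$ Dehn twists that fix a common odd class.
\end{lemma}

\begin{proof}
There are finitely many odd classes, so we may fix one, say $\varepsilon$. Its
stabilizer $G$ has finite index. The square of a Dehn twist acts trivially on
cohomology modulo two, so $P_\gamma^2\in G$. If there is any $k$ as in the
statement, then also $h\in G$.

The curves $\gamma',\gamma''$ and a small loop around $y$ bound a pair of
pants. Hence $\varepsilon(\gamma')\ne\varepsilon(\gamma'')$, and the two curves
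lie in different $G$-orbits. At least one is essential, because
$P_\gamma\ne1$. Lemma \ref{bbf} gives a homogeneous quasimorphism $\varphi$ on
$G$ with $\varphi(P_\gamma^2)\neq0$.

The Dehn twists lying in $G$ form finitely many $G$-conjugacy classes. So
$\varphi(\alpha^e)$ is bounded independently of $\alpha$. Since it equals
$(k/2)\varphi(P_\gamma^2)+\varphi(h)$, the integer $k$ is bounded.
\end{proof}

\subsection{Covers of the plane.}\label{covers}
Jung's method of resolution (see \cite[Chapter 2]{Ko}) gives uniform bounds.

\begin{lemma}\label{jung}
Let $B\subset\PP^2$ be a reduced curve of degree at most $b$. Let $V\to\PP^2$ be
a finite map of degree at most $s$, \'etale outside $B$, with $V$ a normal
irreducible surface. There is a resolution $S\to V$, with composite
$f:S\to\PP^2$, having the following properties.
\begin{enumerate}[A.]
\item It is an isomorphism over $\PP^2\setminus\Sing B$. The divisor
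$f^{-1}(B)$ has simple normal crossings, and those of its components that $f$
does not contract are pairwise disjoint.
\item The number of components of $f^{-1}(B)$, their intersection numbers, and
their multiplicities in $f^*B$ and in the ramification divisor $R$ of $f$ are
bounded in terms of $b$ and $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Blow up $\PP^2$ over $\Sing B$ until the total transform of $B$ has simple
normal crossings and its strict transform is smooth. The number of blow-ups is
bounded in terms of $b$. Normalize in the function field of $V$. The result has
a bounded number of cyclic quotient singularities, of bounded order, lying over
the crossings. Resolve them by Hirzebruch--Jung strings. Then A holds, and the
numbers of components and the multiplicities are bounded. So are the degrees
$H\cdot\Gamma$ of the components $\Gamma$, and the intersection numbers of
distinct components. The self-intersections are then bounded because
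$f^*B\cdot\Gamma=(\deg B)\,H\cdot\Gamma$.
\end{proof}

Suppose that $C\subset S$ is a smooth curve of genus $g$, mapping birationally
onto a nodal plane curve of degree $d>b$. Let $C_V$ be its image in $V$, and
let $E$ be any curve contracted by $f$. Then, with constants depending only on
$b$ and $s$,
\begin{equation}\label{bounds}
C\cdot E\le2,\quad C^2=2g+O(d),\quad C_V^2=C^2+O(1),\quad
K_V\cdot C_V=K_S\cdot C+O(1).
\end{equation}
The first bound holds because $f(C)$ has only double points. The second follows
by adjunction from $K_S\sim-3H+R$ and $0\le R\le O(1)f^*B$. The last two hold
because the correction terms are computed from the numbers $C\cdot E$ and
$K_S\cdot E$ and the intersection matrix of the contracted curves.

\subsection{Questions and results.}\label{results}
We consider the following questions.
\begin{enumerate}[i.]
\item Is the number of connected components of $H(d,g)$ bounded by a
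polynomial in $d$?
\item Suppose that smooth curves on smooth surfaces of degree $s$ have a smooth
limit. What can happen to the surfaces, when $d$ is large compared with $s$?
\end{enumerate}

We answer the first question in the negative (Theorem \ref{main}). Each
connected component contains an irreducible one, so this strengthens the
theorem of \cite{EHM}. The components consist of curves of class
\[
jH+m_1L_1+\dots+m_rL_r
\]
on normal surfaces of degree $s\ge r+3$, where the $L_i$ are skew lines and the
$m_i$ are even. For given $d$ we have on the order of $d^r$ choices of the
$m_i$, and there are at most $d^2$ possible genera.

These families are open by a semiregularity argument (Lemma \ref{open}). To
show that most of them are closed we need an answer to the second question.
Under a parity condition, and for genus near Halphen's bound, the limit surface
is normal (Theorem \ref{normal}). Otherwise the limit curve would meet the
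singular curves of the limit surface with total multiplicity of order $d$. In a
pencil of plane sections, a contact of order $k$ makes a point of the curve
travel $k$ times around a neck of the fiber. Lemma \ref{twists} bounds $k$ in
terms of $s$ alone (Proposition \ref{contact}).

\section{Hilbert schemes $H(d,g)$ with many connected components}\label{proofs}

\subsection{Smooth limits of curves on smooth surfaces.}\label{limits}
We fix $s\ge3$. In this section ``bounded'', $O(1)$ and $O(d)$ refer to
constants that depend only on $s$.

\begin{definition}
Let $(T,0)$ be a smooth pointed algebraic curve with local parameter $t$. An
\emph{even degeneration} consists of flat families of closed subschemes
$\mathcal C\subset\mathcal X\subset\PP^3\times T$ such that
\begin{enumerate}[a.]
\item every $C_t$, including $C_0$, belongs to $H(d,g)$;
\item every $X_t$ is a surface of degree $s$, smooth for $t\ne0$;
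\item for $t\ne0$ the class of $C_t$ in $H^2(X_t,\ZZ/2)$ is a multiple of $H$.
\end{enumerate}
\end{definition}

Consider an even degeneration with $d>s(s-1)$. We shrink $T$ as needed. After a
finite base change, the normalization $\mathcal Y$ of $\mathcal X$ has reduced
special fiber $Y_0$. We have $Y_t=X_t$ for $t\ne0$. Since $\mathcal C$ is smooth
it lifts to $\mathcal Y$, and we regard $C_0$ as a curve in $Y_0$.

Project from a general point of $\PP^3$. This maps $C_0$ birationally onto a
nodal plane curve, and gives a finite map $\mathcal Y\to\PP^2\times T$ of degree
$s$. Let $B$ be the support of the limit of the branch curves of the $X_t$, so
that $\deg B\le s(s-1)$. The map is unramified at the generic points of $Y_0$.
By purity of the branch locus it is \'etale over $(\PP^2\setminus B)\times 0$.
As $d>\deg B$, the set
\[
\Omega=C_0\cap\Sing Y_0
\]
is finite, and $C_0$ lies on a single component of $Y_0$. Let $V$ be the
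normalization of that component. Take $f:S\to\PP^2$ as in Lemma \ref{jung}, and
let $C\cong C_0$ be the strict transform of $C_0$ on $S$.

A \emph{neck} is an irreducible curve $\Gamma\subset S$, not contracted by $f$,
whose image in $Y_0$ lies in $\Sing Y_0$. Every neck is a component of
$f^{-1}(B)$.

Choose general affine coordinates $(z,\ell)$ on $\PP^2$. Let
$Y_{z_0,t}\subset Y_t$ be the preimage of the affine line $z=z_0$. For
$t\neq0$ these curves are the members of a general pencil of plane sections of
$X_t$, with the $s$ base points removed. We may therefore assume the following.
\begin{enumerate}[(P1)]
\item The common point at infinity of the lines $z=z_0$ lies neither on $B$ nor
on the image of $C_0$. For small $t\ne0$ the pencil is a Lefschetz pencil on
$X_t$, with $n=s(s-1)^2$ singular members.
\item Each $p\in\Omega$ lies over the affine plane, and the line $z=z(p)$ is not
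a component of $B$. The plane $z=z(p)$ in $\PP^3$ meets $C_0$ transversally and
contains no other point of $\Omega$.
\end{enumerate}
For $t\ne0$ a smooth $Y_{z,t}$ is homeomorphic to the surface $\Sigma$ of genus
$\binom{s-1}2$ with $s$ punctures.

Let $p\in\Omega$ and let $U$ be a small open disc around $z(p)$. For small
$t\ne 0$ put $Y_U=\bigcup_{z\in U}Y_{z,t}$, an open subset of $X_t$. By (P2),
$C_t\cap Y_U$ consists of $d$ disjoint sections of $Y_U\to U$. We denote by
$\xi$ the section that passes near $p$.

\begin{lemma}\label{parity}
If $U$ is small enough, and then $t$ is small enough, there is a class in
$H^1(Y_U\setminus\xi,\ZZ/2)$ that is nonzero on a small loop around $\xi$.
\end{lemma}

\begin{proof}
The set $Y_U$ misses a plane section of $X_t$. By condition (c), the classes of
the $d$ sections add up to zero in $H^2(Y_U,\ZZ/2)$.

Consider a section other than $\xi$. By (P2) its limit passes through a smooth
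point of the generically reduced affine curve $Y_{z(p),0}$. Join that point to
a puncture by a proper arc in the smooth locus of this curve. The map $(z,t)$
is a submersion along the arc, and the family of curves is trivial near the
punctures. So for small $U$ and $t$ the arc extends to a continuous family of
proper arcs in the $Y_{z,t}$, $z\in U$, starting on the section. Thus the
section is a boundary in Borel--Moore homology, and its class in
$H^2(Y_U,\ZZ/2)$ is zero.

It follows that the class of $\xi$ is zero too. The assertion now follows from
the Gysin sequence $H^1(Y_U\setminus\xi)\to H^0(\xi)\to H^2(Y_U)$ with
coefficients in $\ZZ/2$.
\end{proof}

We will compare $\xi$ with sections whose complexity is independent of $d$. Fix
the coordinates and the projection to the $(z,\ell)$-plane. Put $e=2\cdot s!$,
and let $a_0$ bound the multiplicities of $f^*B$ in Lemma \ref{jung} for
$b=s(s-1)$.

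\begin{definition}
A \emph{model} $(X,\sigma,\beta,\rho,y)$ consists of a smooth surface $X$ of
degree $s$, numbers $\sigma,\rho>0$, a polynomial $\beta(z)$ of degree at most
$a_0$, and a point $y\in X$ over $(\sigma,\beta(\sigma)+\rho)$. We require that
$X$ miss the center of projection and be transversal to the axis of the pencil,
that the members of the pencil with $|z|=\sigma$ be smooth, and that $X$ be
unramified over the torus
\[
\Theta=\{|z|=\sigma,\ |\ell-\beta(z)|=\rho\}.
\]
\end{definition}

Given a model, lift to $X$ the path
\[
\theta\mapsto\bigl(\sigma\exp(i\theta),\ \beta(\sigma\exp(i\theta))+\rho\bigr),
\qquad 0\le\theta\le2\pi e,
\]
starting at $y$. Since $s!$ divides $e$, the lift $\xi'$ is closed. It is a
section of the bundle of punctured curves over the $e$-fold cover of the circle
$|z|=\sigma$. Identify the fiber over $z=\sigma$ with $\Sigma$, and let
$h\in\Mod(\Sigma,y)$ be the monodromy of this bundle with the section $\xi'$.
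Let $\gamma\subset\Sigma$ be the circle through $y$ that lies over $\Theta$.
The monodromy preserves $\gamma$ with its orientation, so $h$ commutes with
$P_\gamma$.

\begin{lemma}\label{models}
Up to homeomorphism of $(\Sigma,y)$, the models give only finitely many pairs
$(\gamma,h)$.
\end{lemma}

\begin{proof}
The models form a semialgebraic set, which has finitely many path components.
Along a path of models the bundles of punctured curves are identified by
Ehresmann's theorem, and $\gamma$ and $\xi'$ move by isotopies.
\end{proof}

\begin{proposition}\label{contact}
In an even degeneration with $d>s(s-1)$, we have $C\cdot\Gamma=O(1)$ for every
neck $\Gamma$.
\end{proposition}

\begin{proof}
Let $x\in C\cap\Gamma$, let $k$ be the intersection multiplicity at $x$, and let
$p\in\Omega$ be the image of $x$. Call $x$ \emph{ordinary} if the line $z=z(p)$
meets $B$ transversally at smooth points and $z(p)$ is not a limit, as $t\to0$,
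of critical values of the pencil. These conditions exclude a bounded number of
values of $z$. By (P2), the number of points $x$ that are not ordinary is
bounded. So it suffices to show that $k$ is bounded and that $x$ is never
ordinary. We may assume that $k\ge2$ or that $x$ is ordinary, and we translate
$z$ so that $z(p)=0$.

\smallskip\noindent\emph{Step 1: local coordinates.}
By (P2), $z$ is a local parameter on $C$ at $x$. It is also one on $\Gamma$:
if $k\ge2$ the two curves are tangent, and if $x$ is ordinary then $f$ is
locally a cyclic cover along a smooth branch of $B$ transversal to $z=0$. So
there are analytic coordinates $(z,w)$ on $S$ at $x$ with
\[
\Gamma=\{w=0\},\qquad C=\{w=z^k\}.
\]
By Lemma \ref{jung}A, any other component of $f^{-1}(B)$ through $x$ is
contracted, and hence is the curve $\{z=0\}$. Put $\beta_0(z)=\ell(z,0)$. The
graph of $\beta_0$ is a branch of $B$, so
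\[
\ell-\beta_0(z)=z^aw^\nu\cdot(\text{unit}),\qquad 0\le a\le a_0,\quad 1\le\nu\le s.
\]
Let $\beta$ be the Taylor polynomial of $\beta_0$ of order $a$. Then
$\psi=(\ell-\beta(z))/z^a$ is holomorphic near $x$, and $\psi(0,w)$ is $w^\nu$
times a unit.

\smallskip\noindent\emph{Step 2: a model.}
Choose a small $\eta>0$ that is not the limit of $|\ell-\beta(z)|/|z|^a$ along
any branch of $B$ over $z=0$. Then choose a sufficiently small general
$\sigma>0$, and put $\rho=\eta\sigma^a$. The torus $\Theta$ misses $B$. One
component of its preimage in $S$ is the torus $\{|z|=\sigma,\ |\psi|=\eta\}$ in
our chart. It is fibered by circles that go once around $w=0$.

This torus and the loop $C\cap\{|z|=\sigma\}$ of the chart lie in the interior
of a bundle of annuli
\[
A=\{|z|=\sigma,\ w_1\le|w|\le w_2\},\qquad w_1>0 .
\]
The compact set $A$ lies in $S\setminus f^{-1}(B)$, which is an open subset of
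$Y_0$ along which $\mathcal Y\to\PP^2\times T$ is \'etale. For small $t\ne0$ we
therefore get a copy of $A$ in $X_t$, with the same map to the plane. Over
$|z|=\sigma$ the section $\xi$ lies in this copy, close to $w=z^k$. Choosing $y$
on the torus over $(\sigma,\beta(\sigma)+\rho)$, we obtain a model
$(X_t,\sigma,\beta,\rho,y)$ whose $\gamma$ and $\xi'$ lie in $A$.

\smallskip\noindent\emph{Step 3: the curve $\gamma$ is not null-homotopic.}
The normal threefold $\mathcal Y$ is Cohen--Macaulay outside a finite set, so
the curve $Y_{\sigma,0}$ is reduced. Let $q\in Y_{\sigma,0}$ be the image of
$(\sigma,0)\in\Gamma$. Since $\Gamma$ is a neck, $Y_0$ is singular at $q$, and
hence so is $Y_{\sigma,0}$.

For small $\rho'$ and then small $t$, let $M$ be the component near $q$ of the
subset $|\ell-\beta_0(\sigma)|\le\rho'$ of $Y_{\sigma,t}$. It is the Milnor fiber
of a smoothing of $(Y_{\sigma,0},q)$, and $\gamma$ is isotopic to one of its
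boundary circles. By \cite{BG}, $M$ is connected with first Betti number
$2\delta_q-r_q+1$, where $\delta_q$ is the delta invariant and $r_q$ the number
of branches. This number is at least $\delta_q>0$.

If $\gamma$ were null-homotopic, that boundary circle would bound a compact
disc in the affine curve $Y_{\sigma,t}$. By the maximum principle for
$\ell-\beta_0(\sigma)$, the disc would be $M$. This is a contradiction.

\smallskip\noindent\emph{Step 4: comparison of monodromies.}
Let $\alpha$ be the monodromy around $|z|=\sigma$ of the curves $Y_{z,t}$ with
the section $\xi$. It is a product of at most $n$ Dehn twists, one for each
singular fiber over the disc. Each of them fixes the odd class obtained by
restricting the class of Lemma \ref{parity} to a fiber.

Now go $e$ times around the circle. Along $\xi$ the coordinate $w$ winds $ek$
times around $0$. Along $\xi'$ we have $\psi=\rho/z^a$, so $w$ winds $-ea/\nu$
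times. Thus the two sections of the bundle of annuli differ by
\[
k'=e\,(k+a/\nu)
\]
turns, and $k'$ is a positive even integer. After moving $\xi(\sigma)$ to $y$
inside the annulus, we have
\begin{equation}\label{mono}
\alpha^e=P_\gamma^{\pm k'}h\qquad\text{in }\Mod(\Sigma,y).
\end{equation}
Lemmas \ref{models} and \ref{twists} show that $k'$ is bounded, and hence so is
$k$.

Suppose finally that $x$ is ordinary. Then there is no singular fiber over
$|z|\le\sigma$, so $\alpha=1$. Also $a=0$, so $\beta$ is constant, and the set
$\{|z|\le\sigma,\ |\ell-\beta|=\eta\}$ misses $B$. Hence $\xi'$ comes from a
section over the whole disc, and $h=1$. Then \eqref{mono} gives
$P_\gamma^{k'}=1$, which contradicts Step 3.
\end{proof}

\begin{theorem}\label{normal}
For each $s\ge3$ there are constants $\kappa>0$ and $d_0$ with the following
property. In every even degeneration with
\[
d\ge d_0,\qquad g\ge(1-\kappa)\frac{d^2}{2s},
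\]
the limit $X_0$ is a normal irreducible surface.
\end{theorem}

\begin{proof}
We take $\kappa\le1/2$, so that $C^2\ge d^2/(2s)-O(d)$ by \eqref{bounds}. Let
$X'$ be the image of $V$ in $\PP^3$. It is a component of $X_0$ with its reduced
structure, of degree $s'\le s$.

We first show that $V\to X'$ is birational. Let $V'$ be the normalization of
$X'$, and let $\mu$ be the degree of $\pi:V\to V'$. The cover $V'\to\PP^2$ is
also \'etale outside $B$, so \eqref{bounds} applies to both surfaces. Thus
$C_V^2$ and $C_{V'}^2$ are both $2g+O(d)$. The class
$C_V-\mu^{-1}\pi^*C_{V'}$ is orthogonal to all pullbacks from $V'$, including
$H$. By the Hodge index theorem its square is at most zero, that is,
$C_V^2\le C_{V'}^2/\mu$. For large $d$ this forces $\mu=1$.

Next we show that $s'=s$. Let $\mathcal N$ be the set of all necks and all
curves contracted by $f$. By Proposition \ref{contact} and \eqref{bounds},
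$C\cdot\Gamma=O(1)$ for $\Gamma\in\mathcal N$. Remove from $\mathcal Y$ the
singular locus of $Y_0$ and the components of $Y_0$ that do not contain $C_0$.
The rest, $\mathcal Y^\circ$, is smooth over $T$ with irreducible special fiber.
The Poincar\'e residue trivializes $\omega_{\mathcal Y^\circ/T}(4-s)$ over
$t\ne0$. After multiplication by a power of $t$, it does so everywhere. Hence
\[
K_S\sim(s-4)H+Z_1
\]
with $Z_1$ supported on $\mathcal N$. On the other hand, adjunction for $X'$
gives
\[
K_S\sim(s'-4)H-\Delta+Z_2,
\]
where $\Delta\ge0$ is the conductor and $Z_2$ is supported on contracted curves.
So $(s-s')H+\Delta\sim Z_2-Z_1$.

Suppose that $s'<s$. Then $Z_2-Z_1$ is big, so some effective divisor supported
on $\mathcal N$ is big. The positive part of its Zariski decomposition is
supported on $\mathcal N$ and has positive square. By Lemma \ref{jung}B there
are only finitely many possibilities for the intersection matrix of
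$\mathcal N$. We can therefore find a divisor $Z$ supported on $\mathcal N$,
with bounded integer coefficients, such that $Z^2\ge1$. The Hodge index theorem
gives $C^2\le(C\cdot Z)^2=O(1)$, which is false for large $d$.

Thus $X_0=X'$ is integral, $\mathcal X$ is normal, $Y_0=X_0$, and $H^2=s$ on
$S$. If $X_0$ is not normal then it is singular along a curve, and there is a
neck $\Gamma$. The class $D=C-(d/s)H$ is orthogonal to $H$, and
\[
-D^2=d^2/s-C^2\le\kappa d^2/s+O(d).
\]
The intersection form is negative definite on $H^\perp$, and the projection of
$\Gamma$ to $H^\perp$ has bounded square. Since $H\cdot\Gamma\ge1$, the
Cauchy--Schwarz inequality gives
\[
C\cdot\Gamma\ \ge\ \frac ds-O(1)\sqrt{\kappa d^2+d}.
\]
For small $\kappa$ and large $d$ this contradicts Proposition \ref{contact}.
\end{proof}

\begin{remark}
The order of contact is not bounded by the degree of a local equation alone,
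which is why we use a condition on the class of $C_t$. Define polynomials by
$v_k+u_k\sqrt{z^2-t^2}=(z+\sqrt{z^2-t^2})^k$. The smooth curves
$(u,v)=(u_k(z,t),v_k(z,t))$ lie on the affine quartics
\[
v^2-(z^2-t^2)u^2=t^{2k},
\]
which are smooth for $t\ne0$. The limit curve has contact of order $k-1$ with
the double line $u=v=0$ of the limit surface.
\end{remark}

\subsection{The families $W(j,m)$.}\label{families}
We now fix $r\ge1$ and an odd integer $s\ge r+3$. Constants may depend on $r$
and $s$.

\begin{definition}
Let $m=(m_1,\dots,m_r)$ be a sequence of positive even integers. Put
$\delta=\sum m_i$, and let $j>s+(s-2)\delta$. We denote by $W(j,m)$ the set of
smooth connected curves $C\subset\PP^3$ with the following property. There are
a normal surface $X\supset C$ of degree $s$ and pairwise disjoint lines
$L_1,\dots,L_r$ in the smooth locus of $X$ such that
\[
C\sim jH+m_1L_1+\dots+m_rL_r\quad\text{on }X.
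\]
\end{definition}

Such a curve is a Cartier divisor on $X$, and $L_i^2=2-s$. So
$W(j,m)\subset H(d,g)$, where
\begin{equation}\label{dg}
d=js+\delta,\qquad 2g-2=\frac{d^2-\delta^2}{s}-(s-2)\sum m_i^2+(s-4)d.
\end{equation}

If $L_i$ is the line $x_0=x_1=0$ and $X$ has equation $x_0F_0+x_1F_1=0$, then
$F_1/x_0=-F_0/x_1$ generates $\mathcal O_X(L_i+(s-2)H)$ along $L_i$. Hence this
sheaf is globally generated, and $C-sH$ is very ample. Mumford's vanishing
theorem for normal surfaces \cite{Mu3} says that $H^1(X,\mathcal A^{-1})=0$ for
$\mathcal A$ ample. With Serre duality it gives
\begin{equation}\label{vanish}
H^1(\mathcal O_X(sH-C))=0,\qquad H^1(\mathcal O_X(C))=H^2(\mathcal O_X(C))=0.
\end{equation}

The linear forms vanishing on one of the lines restrict onto all linear forms
on any other. Taking products, we see that the restriction map
\begin{equation}\label{restr}
H^0(\mathcal O_{\PP^3}(k))\longrightarrow\bigoplus_iH^0(\mathcal O_{L_i}(k))
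\end{equation}
is surjective for $k\ge r-1$.

\begin{lemma}\label{irred}
The set $W(j,m)$ is nonempty, constructible and irreducible. The curves for
which $X$ is smooth are dense in it.
\end{lemma}

\begin{proof}
By \eqref{restr}, the surfaces of degree $s$ through $r$ skew lines form a
projective bundle over the variety of $r$-tuples of skew lines. The ideal sheaf
of the lines is generated by forms of degree $r$. So the general such surface
is smooth along the lines, and by Bertini's theorem it is smooth everywhere.
Over the open set where $X$ is normal and smooth along the lines, the very ample
systems $|jH+\sum m_iL_i|$ form a projective bundle, by \eqref{vanish}. The set
$W(j,m)$ is the image of a nonempty open subset of that bundle.
\end{proof}

The next proof is the semiregularity argument for divisors
\cite[Lecture 23]{Mu2}, \cite{Bl}, applied to all the lines at once.

\begin{lemma}\label{open}
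The set $W(j,m)$ is open in $H(d,g)$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be a deformation of $C\in W(j,m)$ over $\mathbb C[[t]]$. As
$W(j,m)$ is constructible, it suffices to show that the generic fiber has the
defining property. By \eqref{vanish} we have $H^1(\mathcal I_C(s))=0$. So $X$
extends to a flat family $\mathcal X\supset\mathcal C$, on which $\mathcal C$ is
a relative Cartier divisor.

Suppose that the lines have been lifted to relative divisors $\mathcal L_i$ on
$\mathcal X$ modulo $t^k$. Since $H^1(\mathcal O_X)=0$, we have
\begin{equation}\label{iso}
\mathcal O(\mathcal C-jH)\cong\mathcal O\Bigl(\sum m_i\mathcal L_i\Bigr)
\end{equation}
modulo $t^k$. Let $o_i\in H^1(\mathcal O_{L_i}(L_i))$ be the obstruction to
lifting $\mathcal L_i$ modulo $t^{k+1}$. The obstruction to lifting
$\mathcal O(\mathcal L_i)$ is its coboundary $\partial o_i\in H^2(\mathcal O_X)$.
Obstructions for line bundles are additive, and the left side of \eqref{iso}
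lifts. So $\sum m_i\,\partial o_i=0$. The map
\[
\bigoplus_iH^1(\mathcal O_{L_i}(L_i))\longrightarrow H^2(\mathcal O_X)
\]
is dual to \eqref{restr} in degree $s-4\ge r-1$, and is therefore injective.
Hence every $o_i$ is zero.

By induction and Grothendieck's existence theorem, the lines and the
isomorphism \eqref{iso} extend over $\mathbb C[[t]]$. Normality of the surface,
disjointness of the lines, and smoothness of the surface along them are open
conditions.
\end{proof}

\begin{lemma}\label{closed}
There are positive constants $c,\lambda,d_0$ and a finite set $\mathcal Q$ of
nonzero rational quadratic forms in $r$ variables such that $W(j,m)$ is closed
in $H(d,g)$ whenever
\[
d\ge d_0,\qquad\delta\le\lambda d,\qquad |Q(m)|>c\ \text{ for all }Q\in\mathcal Q.
\]
\end{lemma}

\begin{proof}
Let $C_0\in H(d,g)$ lie in the closure. By Lemma \ref{irred} there is a family
$\mathcal C$ over a smooth pointed curve, with special fiber $C_0$, whose other
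fibers belong to $W(j,m)$ and lie on smooth surfaces. After a finite base
change the surfaces and the lines also form families $\mathcal X$ and
$\mathcal L_i$. The $m_i$ are even, so $\mathcal C\subset\mathcal X$ is an even
degeneration. By \eqref{dg} we have $2g\ge d^2/s-s\delta^2$. Hence for small
$\lambda$ and large $d_0$, Theorem \ref{normal} shows that $X_0$ is normal.

Let $L_1,\dots,L_r\subset X_0$ be the limit lines. A priori they may meet,
coincide, or pass through singular points. Since $X_0$ is integral, the linear
equivalence on the general fiber extends over $\mathcal X$ near $X_0$.
Restricting to the smooth locus of $X_0$, we get the equivalence of Weil
divisors
\begin{equation}\label{limitclass}
C_0\sim jH+\sum m_iL_i .
\end{equation}

Apply Lemma \ref{jung} to a general projection of $V=X_0$, taking for $B$ the
union of the branch curve and the images of the lines. It shows that the matrix
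$(L_i\cdot L_k)$ belongs to a finite set that depends only on $r$ and $s$. The
same is then true of the quadratic form
\[
Q(u_1,\dots,u_r)=\Bigl(\sum u_iL_i\Bigr)^2+(s-2)\sum u_i^2 .
\]
Let $\mathcal Q$ be the set of nonzero forms that arise in this way from $r$
lines on a normal surface of degree $s$. By \eqref{limitclass} we have
$Q(m)=C_0^2-C_t^2$. Now $C_t^2=2g-2-(s-4)d$, and \eqref{bounds} gives
$C_0^2=2g-2-(s-4)d+O(1)$. So $|Q(m)|\le c$ for a constant $c$, and the
hypothesis on $m$ forces $Q=0$.

Thus $L_i^2=2-s$, and $L_i\cdot L_k=0$ for $i\ne k$. The lines are therefore
distinct. They are also disjoint, since distinct curves that meet have positive
intersection number. Let $\pi:\widetilde X\to X_0$ be the minimal resolution.
Write $\pi^*L_i=\widetilde L_i+E_i$ and $\pi^*K_{X_0}=K_{\widetilde X}+D$, where
$E_i$ and $D$ are effective and exceptional. Then
\[
-2=L_i^2+K_{X_0}\cdot L_i=-2+\widetilde L_i\cdot(E_i+D).
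\]
If $L_i$ passed through a singular point we would have
$\widetilde L_i\cdot E_i>0$. So the lines lie in the smooth locus, and
$C_0\in W(j,m)$ by \eqref{limitclass}.
\end{proof}

\subsection{The number of components.}

\begin{theorem}\label{main}
For every integer $N$ there is a $d_N$ with the following property. For each
$d\ge d_N$ there is a genus $g$ such that the Hilbert scheme $H(d,g)$ of smooth
connected curves in $\PP^3$ has more than $d^N$ connected components.
\end{theorem}

\begin{proof}
We may assume that $N\geq0$. Take $r=N+3$ and an odd $s\ge r+3$. Let
$c,\lambda,\mathcal Q$ be as in Lemma \ref{closed}, with $\lambda\le1/s^2$. For
large $d$ consider the sequences $m$ of positive even integers with
\[
\delta\le\lambda d,\qquad\delta\equiv d\pmod s,
\]
and put $j=(d-\delta)/s$. Then $j>s+(s-2)\delta$. Since $s$ is odd, there are at
least $c_1d^r$ such sequences, for a constant $c_1>0$.

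On integer points, each $Q\in\mathcal Q$ takes only finitely many values in
$[-c,c]$. It takes each of them at $O(d^{r-1})$ of our sequences, because
$Q\ne0$. Discard those sequences. For every remaining $m$, Lemmas \ref{irred},
\ref{open} and \ref{closed} show that $W(j,m)$ is a connected component of
$H(d,g)$, with $g$ given by \eqref{dg}.

Suppose that a curve lies in both $W(j,m)$ and $W(j',m')$, with $j\le j'$. As
$d>s^2$, it lies on only one integral surface of degree $s$. On that surface
\[
\sum m_iL_i\sim(j'-j)H+\sum m_i'L_i'.
\]
The left side is supported on curves with negative definite intersection
matrix, so it is the only member of its linear system. Hence $j=j'$, and $m'$
is a permutation of $m$.

We have thus found at least $c_2d^r$ distinct connected components of
$\bigsqcup_gH(d,g)$, for a constant $c_2>0$. There are at most $d^2$ possible
genera. So some $H(d,g)$ has at least $c_2d^{r-2}=c_2d^{N+1}$ connected
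components, which is more than $d^N$ for large $d$.
\end{proof}

\begin{remark}
Each of the connected components just constructed is irreducible, so it is an
irreducible component of $H(d,g)$ that meets no other. Our argument gives no
explicit value for $d_N$, because Lemmas \ref{twists} and \ref{models} are
finiteness statements. In particular, we do not know whether the number of
connected components can be as large as $\exp(d^{\,\theta})$ for some fixed
$\theta>0$.
\end{remark}

\begin{thebibliography}{EHM}

\bibitem[Ba]{Ba} C.~Bavard, \emph{Longueur stable des commutateurs},
Enseign. Math. \textbf{37} (1991), 109--150.

\bibitem[BBF]{BBF} M.~Bestvina, K.~Bromberg and K.~Fujiwara, \emph{Stable
commutator length on mapping class groups}, Ann. Inst. Fourier \textbf{66}
(2016), 871--898.

\bibitem[Bl]{Bl} S.~Bloch, \emph{Semi-regularity and de Rham cohomology},
Invent. Math. \textbf{17} (1972), 51--66.

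\bibitem[BG]{BG} R.-O.~Buchweitz and G.-M.~Greuel, \emph{The Milnor number and
deformations of complex curve singularities}, Invent. Math. \textbf{58} (1980),
241--281.

\bibitem[Ein]{Ein} L.~Ein, \emph{Hilbert scheme of smooth space curves},
Ann. Sci. \'Ecole Norm. Sup. \textbf{19} (1986), 469--478.

\bibitem[EH]{EH} Ph.~Ellia and R.~Hartshorne, \emph{Smooth specializations of
space curves: questions and examples}, in Commutative Algebra and Algebraic
Geometry (Ferrara), Lecture Notes in Pure and Appl. Math. 206, Dekker, 1999,
53--79.

\bibitem[EHM]{EHM} Ph.~Ellia, A.~Hirschowitz and E.~Mezzetti, \emph{On the
number of irreducible components of the Hilbert scheme of smooth space curves},
Internat. J. Math. \textbf{3} (1992), 799--807.

\bibitem[EK]{EK} H.~Endo and D.~Kotschick, \emph{Bounded cohomology and
non-uniform perfection of mapping class groups}, Invent. Math. \textbf{144}
(2001), 169--175.

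\bibitem[FM]{FM} B.~Farb and D.~Margalit, \emph{A Primer on Mapping Class
Groups}, Princeton University Press, 2012.

\bibitem[H1]{H1} R.~Hartshorne, \emph{Connectedness of the Hilbert scheme},
Publ. Math. IH\'ES \textbf{29} (1966), 5--48.

\bibitem[H2]{H2} R.~Hartshorne, \emph{Questions of connectedness of the Hilbert
scheme of curves in $\PP^3$}, arXiv:math/0104265.

\bibitem[HLS]{HLS} R.~Hartshorne, P.~Lella and E.~Schlesinger, \emph{Smooth
curves specialize to extremal curves}, Math. Ann. \textbf{361} (2015), 459--476.

\bibitem[KO]{KO} J.~O.~Kleppe and J.~C.~Ottem, \emph{Components of the Hilbert
scheme of space curves on low-degree smooth surfaces}, Internat. J. Math.
\textbf{26} (2015); arXiv:1204.4819.

\bibitem[Ko]{Ko} J.~Koll\'ar, \emph{Lectures on Resolution of Singularities},
Ann. of Math. Studies 166, Princeton University Press, 2007.

\bibitem[Ku]{Ku} S.~Kumar, \emph{An approach towards the Koll\'ar--Peskine
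problem via the instanton moduli space}, arXiv:1202.1267.

\bibitem[MK]{MK} N.~Mohan Kumar, \emph{Smooth degeneration of complete
intersection curves in positive characteristic}, Invent. Math. \textbf{104}
(1991), 313--319.

\bibitem[Mu1]{Mu1} D.~Mumford, \emph{The topology of normal singularities of an
algebraic surface and a criterion for simplicity}, Publ. Math. IH\'ES \textbf{9}
(1961), 5--22.

\bibitem[Mu2]{Mu2} D.~Mumford, \emph{Lectures on Curves on an Algebraic
Surface}, Ann. of Math. Studies 59, Princeton University Press, 1966.

\bibitem[Mu3]{Mu3} D.~Mumford, \emph{Pathologies III}, Amer. J. Math.
\textbf{89} (1967), 94--104.

\end{thebibliography}
\end{document}
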